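\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks = true]{hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\O}{\mathbb{O}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Undecidability of modular branching]{Undecidability of branching for reductive groups in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

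\begin{document}

\begin{abstract}
Let $H$ be a reductive group in characteristic $p$, possibly disconnected, and let $V$ be an $H$-module. We ask which simple $\GL(V)$-modules contain a nonzero $H$-fixed vector. We show that (i)~if the identity component of $H$ is a torus, the answer is given by a finite automaton; (ii)~for every other $H$, including $\SL_2$, there is a module $V$ for which the question is PSPACE-complete, and undecidable in one-parameter families of weights; and (iii)~such a module can be obtained by reduction from characteristic $0$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\bk$ be an algebraic closure of $\F_p$, and let $H$ be an affine algebraic group over $\bk$ whose identity component $H^\circ$ is reductive. Given a finite-dimensional $H$-module $V$, each simple $\GL(V)$-module $L(\lambda)$ can be restricted to $H$. The most basic case of the \emph{branching problem} is to describe the set of $\lambda$ such that $L(\lambda)^H \neq 0$. In this paper we determine the groups $H$ for which this set always obeys a finite rule in the base-$p$ digits of $\lambda$. For all other groups we show that it can encode the halting problem.

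In characteristic $0$ the corresponding set is a finitely generated monoid, by a theorem of Brion and Knop (see~\cite{elashvili}). There are reasons to hope for a modular substitute. Achar, Hardesty and Riche~\cite{ahr} classified the simple $H$-modules. When $p \nmid |H/H^\circ|$, they also showed that $H$-modules form a highest weight category, and that the decomposition map from characteristic $0$ is an isomorphism. Kleshchev~\cite{kleshchev} found combinatorial rules for the first level of the restriction from $\GL_n$ to $\GL_{n-1}$. Finally, Steinberg's tensor product theorem builds every $L(\lambda)$ from finitely many modules, and recursions in the digits of a weight are known or expected in several related problems; see for instance~\cite{kmrr,lw}.

Our results are as follows.
\begin{enumerate}
\item If $H^\circ$ is a torus, then the set of $\lambda$ with $L(\lambda)^H \neq 0$ is $p$-automatic for every $V$, whether or not $p$ divides $|H/H^\circ|$ (Theorem~\ref{thm:torus}).
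\item If $H^\circ$ is not a torus, then all iterated compositions of two given left exact functors on the modules over a finite-dimensional $\F_p$-algebra can be realized in the spaces $L(n\varpi_1)^H$ for a single $V$ (Theorem~\ref{thm:realization}). This module can be chosen to lift to characteristic $0$ (Theorem~\ref{thm:lift}).
\item In the latter case, every language decidable in linear space is realized by the condition $L(n\varpi_1)^H \neq 0$. For a suitable $V$ this condition is PSPACE-complete, and no algorithm decides whether it holds somewhere along a given sequence $n = aq^m+b$ (Theorem~\ref{thm:undecidable}).
\end{enumerate}
In~(3) the prime, the two groups and the homomorphism between them are all fixed, and only the weight varies. This distinguishes the result from the torsion phenomena of~\cite{williamson}, where the rank grows. The modules $V$ that we construct are not semisimple. In particular, we do not settle the corresponding questions for Levi subgroups or for tensor products of two simple modules.

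Some ingredients are classical. Lemma~\ref{lem:finite} is a form of Bryant's argument~\cite{bryant}. The encoding of modules by systems of subspaces goes back to Brenner~\cite{brenner}. Tensor recursions for matrices are familiar from the theory of self-similar groups, and undecidability of vanishing questions for graded algebras is due to Anick~\cite{anick}. The new point is that taking invariants under successive Frobenius kernels in a Steinberg tensor product can iterate arbitrary left exact functors.

\section{Groups whose identity component is a torus}
\label{sec:torus}

This section fixes notation and treats the case where a finite rule exists.

\subsection{Setting}

All modules in this paper are finite-dimensional, and all group representations are algebraic. We write $M^{(t)}$ for the $t$-th Frobenius twist of a representation $M$.

Let $V$ be an $H$-module of dimension $N$, and let $\varpi_i$ be the highest weight of the $\GL(V)$-module $\bigwedge^i V$. We identify the polynomial dominant weight $\sum \lambda_i\varpi_i$ with $(\lambda_1,\dots,\lambda_N) \in \Z_{\geq 0}^N$, and we put
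\[
\cB(H,V) = \{\lambda \in \Z_{\geq 0}^N \mid L(\lambda)^H \neq 0\}.
\]
Write $\lambda = \sum_t p^t\lambda^t$ with digits $\lambda^t \in \{0,\dots,p-1\}^N$. Steinberg's theorem~\cite[II.3.17]{jantzen} says that
\begin{equation}\label{eqn:steinberg}
L(\lambda) \cong \bigotimes_t L(\lambda^t)^{(t)}.
\end{equation}
A subset of $\Z_{\geq 0}^N$ is \emph{$p$-automatic} if the digit strings of its elements are recognized by a finite automaton. It makes no difference to allow nondeterministic automata; see~\cite{as}.

\subsection{Tensor products for a finite group}

Let $\Pi$ be a finite group. For $\bk\Pi$-modules $M$ and $M'$, write $M \sim M'$ if each embeds in a direct sum of copies of the other. This equivalence relation is compatible with tensor products, so the classes form a commutative monoid. Whether $M^\Pi$ vanishes depends only on the class of $M$.

\begin{lem}\label{lem:finite}
Every finitely generated submonoid of this monoid is finite.
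\end{lem}

\begin{proof}
It suffices to show that the tensor powers of a module $M \neq 0$ fall into finitely many classes. Let $Z \subset \Pi$ be the subgroup acting by scalars, say through the character $\chi$. Then $M^{\otimes n}$ embeds in $\Ind_Z^\Pi(M^{\otimes n})$, which is a sum of copies of $\Ind_Z^\Pi(\chi^n)$.

Since $\bk$ is infinite, there is a vector $v \neq 0$ in $M$ that is not an eigenvector of any element outside $Z$. Its translates by coset representatives for $\Pi/Z$ are pairwise nonproportional, so their $n$-th tensor powers are linearly independent when $n \geq |\Pi|$. Hence $M^{\otimes n} \sim \Ind_Z^\Pi(\chi^n)$ for such $n$, and $\chi$ has finite order.
\end{proof}

\subsection{The automaton}

\begin{thm}\label{thm:torus}
If $H^\circ$ is a torus, then $\cB(H,V)$ is $p$-automatic for every $V$.
\end{thm}

\begin{proof}
Finitely generated subgroups of $H(\bk)$ are finite, so $H = H^\circ\Pi$ for some finite subgroup $\Pi$. Let $Y$ be the character lattice of $H^\circ$. By~\eqref{eqn:steinberg},
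\[
L(\lambda)^{H^\circ} = \bigoplus_{\substack{y_0,y_1,\ldots \in Y\\ \sum p^ty_t = 0}} \ \bigotimes_t \bigl(L(\lambda^t)_{y_t}\bigr)^{(t)},
\]
and $\Pi$ permutes the summands. Thus $L(\lambda)^H \neq 0$ if and only if some summand has a nonzero vector fixed by its stabilizer $\Pi' = \bigcap_t \mathrm{Stab}_\Pi(y_t)$.

There are finitely many nonzero weight spaces $L(a)_y$ with $a$ a digit. As a module for any subgroup of $\mathrm{Stab}_\Pi(y)$, each of them is defined over a finite field. The isomorphism classes of their Frobenius twists are therefore periodic, with some common period $e$.

The automaton first guesses $\Pi'$. On reading $\lambda^t$, it guesses a weight $y_t$ of $L(\lambda^t)$ fixed by $\Pi'$. It stores the following data:
\begin{itemize}
\item the residue of $t$ modulo $e$;
\item the carry $z_{t+1} = (z_t+y_t)/p$, where $z_0 = 0$, rejecting if it is not in $Y$;
\item the intersection of the stabilizers of the weights chosen so far;
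\item the class, for the group $\Pi'$, of the tensor product formed so far.
\end{itemize}
The carries are bounded, so by Lemma~\ref{lem:finite} there are finitely many states. The automaton accepts if, at the end, the carry is $0$, the intersection is $\Pi'$, and the modules in the stored class have nonzero invariants.
\end{proof}

\section{Realization of left exact functors}
\label{sec:realization}

In this section and the next we assume that $H^\circ$ is not a torus. We construct modules $V$ for which the spaces $L(n\varpi_1)^H$ can be prescribed.

\subsection{Setting}
\label{ss:setting}

Let $K_\ad$ be the adjoint group of $H^\circ$, and let $K$ be its simply connected cover. We regard both as split groups over $\Z$, with a pinning. Conjugation defines a surjection
\begin{equation}\label{eqn:quotient}
H \to K_\ad \rtimes \Gamma,
\end{equation}
where $\Gamma$ is a group of pinned automorphisms. Our $H$-modules will be pulled back along this map.

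We work with $K$-modules over $\F_p$, and extend scalars to $\bk$ at the end. For such a module, $M^{(t)}$ is the pullback of $M$ along the $t$-th power of the Frobenius endomorphism, whose kernel we denote by $K_t$. We will constantly use the equalities
\[
(M \otimes M'^{(t)})^K = (M^{K_t} \otimes M'^{(t)})^K, \qquad (M^{(t)})^K = M^K.
\]
For given $M$ and $M'$ we have $\Hom_{K_t}(M,M') = \Hom_K(M,M')$ when $t$ is large~\cite[I.9.8]{jantzen}.

Let $T \subset B \subset K$ be the maximal torus and the negative Borel subgroup, let $\bX = X^*(T)$, and let $\rho$ be the half-sum of the positive roots. We write $\nabla(\nu) = \Ind_B^K(\nu)$. We fix the following $K_\ad$-modules.

First, let $Q = \nabla(2(p-1)\rho)$. Then $Q^K = 0$, but there is a surjection of $K$-modules $Q \to \F_p$. Indeed, $Q$ is the space of morphisms $\mathrm{Fr}_*\mathcal{O}_{K/B} \to \mathcal{O}_{K/B}$, and evaluation at $1$ is nonzero because $K/B$ is Frobenius split~\cite[Chapter~2]{bk}.

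In particular $Q$ is not semisimple. Hence we can choose a nonsplit extension of $K_\ad$-modules
\[
0 \to S_0 \to E \to S_1 \to 0
\]
with $S_0$ and $S_1$ simple. We have $S_0 \not\cong S_1$ by~\cite[II.2.12]{jantzen}.

Next, let $C$ be a simple $K_\ad$-module whose highest weight has positive, pairwise distinct coordinates. The twists ${}^\gamma C$, for $\gamma \in \Gamma$, are then nontrivial and pairwise nonisomorphic.

Finally, choose $c \geq 1$ such that $\Hom_{K_c}$ and $\Hom_K$ agree for any two of the modules $\F_p$, $Q$, $S_0$, $S_1$, $E$, ${}^\gamma C$.

\subsection{Full bimodules}

Let $\Lambda$ be a finite-dimensional $\F_p$-algebra. Let $\bP$ be a $K_\ad$-module with a commuting right action of $\Lambda$, for which it is projective. We say that $\bP$ is \emph{full of level $d$} if the natural map
\[
\Hom_\Lambda(N,N') \to \Hom_{K_d}(\bP \otimes_\Lambda N, \bP \otimes_\Lambda N')
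\]
is bijective for all left $\Lambda$-modules $N$, $N'$. Note that $K$ then acts trivially on the right-hand side.

\begin{lem}\label{lem:full-tensor}
Suppose that $\bP$ is full of level $d$ for $\Lambda$, and that $\bP'$ is full of level $d'$ for $\Lambda'$. Then $\bP \otimes \bP'^{(d)}$ is full of level $d+d'$ for $\Lambda \otimes \Lambda'$.
\end{lem}

\begin{proof}
Let $N_1$ and $N_2$ be $\Lambda \otimes \Lambda'$-modules, and put $M_i = \bP'^{(d)} \otimes_{\Lambda'} N_i$. These are $\Lambda$-modules with a commuting action of $K$ that is trivial on $K_d$. Since $\bP$ is full, we have a $K$-equivariant isomorphism
\[
\Hom_{K_d}(\bP \otimes_\Lambda M_1, \bP \otimes_\Lambda M_2) \cong \Hom_\Lambda(M_1,M_2).
\]
Since $\bP'$ is full, the $K_{d+d'}$-invariants on the right are the $\Lambda$-linear elements of $\Hom_{\Lambda'}(N_1,N_2)$.
\end{proof}

\begin{prop}\label{prop:full}
For every $\Lambda$ there is a bimodule $\bP$ that is full of some level $d \geq c$, and such that each $\bP \otimes_\Lambda N$ restricts to $K_c$ as a direct sum of copies of $C$.
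\end{prop}

\begin{proof}
Let $\Lambda_2$ be the path algebra whose modules are linear maps $W_1 \to W_0$. To such a map we assign the pushout of
\[
W_0 \otimes S_0 \leftarrow W_1 \otimes S_0 \to W_1 \otimes E.
\]
This functor is exact, and it sends the three indecomposable $\Lambda_2$-modules to $S_0$, $E$ and $S_1$. The $K_c$-morphisms among these three modules are spanned by the identities and the maps $S_0 \to E$ and $E \to S_1$. So the functor is given by a full bimodule of level $c$.

The module $C$ is full of level $c$ for the algebra $\F_p$. By Lemma~\ref{lem:full-tensor}, for each $m$ we obtain a full bimodule of level $(m+1)c$ for $\Lambda_2^{\otimes m}$, of the form $C \otimes \bP'^{(c)}$.

Now let $a_1,\dots,a_g$ generate $\Lambda$, and set $m = g+3$. To a $\Lambda$-module $N$ we assign the space $N \oplus N$ with the following $m$ subspaces: the two summands, the diagonal, and the graphs of the $a_i$. This functor is exact and fully faithful. A space with $m$ subspaces is a $\Lambda_2^{\otimes m}$-module, i.e., a commutative $m$-cube of vector spaces: put the space at the terminal vertex, the subspaces at its $m$ neighbors, and $0$ elsewhere.

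Composing, we obtain an exact functor from $\Lambda$-modules to $K_\ad$-modules that is fully faithful over $K_{(m+1)c}$. Its value on $\Lambda$ is the desired bimodule.
\end{proof}

From now on we fix $\Lambda$, $\bP$ and $d$, and we write $\Phi(N) = \bP \otimes_\Lambda N$.

\subsection{The module attached to a functor}

All functors will be $\F_p$-linear. By the Eilenberg--Watts theorem, a left exact endofunctor $F$ of the category of $\Lambda$-modules has the form $\Hom_\Lambda(\bM,-)$ for a finite-dimensional $\Lambda$-bimodule $\bM$. The right action on $\bM$ makes $\Phi(\bM)^*$ into a left $\Lambda$-module. For $e \geq d$ we put
\[
X(F,e) = \bP^{(e)} \otimes_\Lambda \Phi(\bM)^*,
\]
with $K$ acting on both factors. Since $\bP$ is projective over $\Lambda$,
\begin{equation}\label{eqn:restriction}
\text{$X(F,e)|_{K_e}$ is a direct summand of a sum of copies of $\Phi(\bM)^*$.}
\end{equation}

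\begin{lem}\label{lem:contraction}
For every $\Lambda$-module $N$ there is an isomorphism of $K$-modules
\[
\bigl(\Phi(N) \otimes X(F,e)\bigr)^{K_d} \cong \Phi(F(N))^{(e)}.
\]
\end{lem}

\begin{proof}
The module $\bP^{(e)}$ is projective over $\Lambda$ and trivial on $K_d$. So the left-hand side is
\[
\bP^{(e)} \otimes_\Lambda \Hom_{K_d}(\Phi(\bM),\Phi(N)) \cong \bP^{(e)} \otimes_\Lambda \Hom_\Lambda(\bM,N). \qedhere
\]
\end{proof}

\subsection{Words and weights}
\label{ss:words}

Fix left exact endofunctors $F_0$ and $F_1$, two $\Lambda$-modules $N_{\mathrm{in}}$ and $N_{\mathrm{out}}$, and an integer $s \geq \max(d,3c)$. We put
\begin{gather*}
X_{\mathrm{in}} = \Phi(N_{\mathrm{in}})^{(s+2c)}, \qquad X_{\mathrm{out}} = \Phi(N_{\mathrm{out}})^*, \\
X_a = X(F_a,s+ac) \quad (a = 0,1), \\
V_0 = X_{\mathrm{in}} \oplus X_0 \oplus X_1 \oplus X_{\mathrm{out}}.
\end{gather*}
To a word $w = w_1 \cdots w_r$ in the letters $0$ and $1$ we attach the integers
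\begin{equation}\label{eqn:positions}
t_0 = 0, \quad t_1 = s+2c, \quad t_{i+1} = t_i+s+w_ic \ \ (1 \leq i \leq r), \qquad n(w) = \sum_{i=0}^{r+1} p^{t_i}.
\end{equation}
Thus $w$ is recorded in the gaps between the nonzero digits of $n(w)$. We also write $F_w = F_{w_r} \circ \cdots \circ F_{w_1}$.

\begin{lem}\label{lem:matching}
For $0 \leq i \leq r+1$, let $Y_i = {}^{\gamma_i}X_{a_i}$, where $a_i \in \{\mathrm{in},0,1,\mathrm{out}\}$, $\gamma_i \in \Gamma$, and $\gamma_0 = 1$. The space
\begin{equation}\label{eqn:product}
\Bigl(\bigotimes_{i=0}^{r+1} Y_i^{(t_i)}\Bigr)^K
\end{equation}
vanishes unless $(a_0,\dots,a_{r+1}) = (\mathrm{in},w_1,\dots,w_r,\mathrm{out})$ and all $\gamma_i = 1$. In that case it is isomorphic to $\Hom_\Lambda(N_{\mathrm{out}},F_w(N_{\mathrm{in}}))$.
\end{lem}

\begin{proof}
Say that a module has \emph{type $(D,t)$} if its restriction to $K_{t+c}$ is a sum of copies of $D^{(t)}$. Such a module is trivial on $K_t$. The module $\Phi(N)^{(t)}$ has type $(C,t)$. By~\eqref{eqn:restriction}, the module $Y_i^{(t_i)}$ has type
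\[
({}^{\gamma_i}C,\,t_i+s+2c) \ \text{ if } a_i = \mathrm{in}, \qquad ({}^{\gamma_i}C^*,\,t_i) \ \text{ otherwise.}
\]
Our choice of $c$ gives two tests. A tensor product has no $K_{t+c}$-invariants if
\begin{enumerate}
\item[(a)] one factor has type $({}^\gamma C,t)$ or $({}^\gamma C^*,t)$, and all others are trivial on $K_{t+c}$; or
\item[(b)] two factors have types $(C,t)$ and $({}^\gamma C^*,t)$ with $\gamma \neq 1$, and all others are trivial on $K_{t+c}$.
\end{enumerate}
We call $t$ the level of the test. Put $Z_j = \bigotimes_{i \geq j} Y_i^{(t_i)}$.

We first claim that $Z_j^K = 0$ for $1 \leq j \leq r+1$. Suppose not. Test~(a) at level $t_j$ forces $a_j = \mathrm{in}$. If $j \leq r$, then $t_{j+1}+c \leq t_j+s+2c$, so test~(a) at level $t_{j+1}$ forces $a_{j+1} = \mathrm{in}$ as well. Since $s \geq 3c$, all factors of $Z_j$ after the first are now trivial on $K_{t_j+s+3c}$. Test~(a) at level $t_j+s+2c$ gives a contradiction, and the claim follows.

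Now assume that~\eqref{eqn:product} is nonzero. Test~(a) at level $0$ forces $a_0 = \mathrm{in}$. Suppose inductively that $1 \leq i \leq r+1$, that the factors before the $i$-th are as in the statement, and that~\eqref{eqn:product} is isomorphic to
\[
\bigl(\Phi(N)^{(t_i)} \otimes Z_i\bigr)^K, \qquad \text{where } N = F_{w_{i-1}} \cdots F_{w_1}(N_{\mathrm{in}}).
\]
The two tests at level $t_i$ show that $a_i \neq \mathrm{in}$ and $\gamma_i = 1$. We next take $K_{t_i+d}$-invariants, noting that this group acts trivially on $Z_{i+1}$.

If $a_i = \mathrm{out}$, our space becomes $\Hom_\Lambda(N_{\mathrm{out}},N) \otimes Z_{i+1}^K$. By the claim we must have $i = r+1$, and we are done.

If $a_i \in \{0,1\}$, then by Lemma~\ref{lem:contraction} it becomes
\[
\bigl(\Phi(F_{a_i}(N))^{(t)} \otimes Z_{i+1}\bigr)^K, \qquad \text{where } t = t_i+s+a_ic.
\]
If $i = r+1$, or if $t = t_{i+1}-c$, this vanishes by test~(a) at level $t$. If $t = t_{i+1}+c$, then test~(a) at level $t_{i+1}$ forces $a_{i+1} = \mathrm{in}$, and the space again vanishes by test~(a) at level $t$. Hence $i \leq r$ and $t = t_{i+1}$, which means that $a_i = w_i$. This completes the induction.

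For the sequence of factors in the statement, the same applications of Lemma~\ref{lem:contraction} compute~\eqref{eqn:product} without any nonvanishing assumption.
\end{proof}

\subsection{The realization theorem}

For a $K_\ad$-module $M$, let $I(M)$ be the $H$-module obtained by inducing $M$ to $K_\ad \rtimes \Gamma$, extending scalars to $\bk$, and pulling back along~\eqref{eqn:quotient}.

\begin{thm}\label{thm:realization}
Assume that $H^\circ$ is not a torus. Let $\Lambda$ be a finite-dimensional $\F_p$-algebra, and let $F_0$, $F_1$, $N_{\mathrm{in}}$, $N_{\mathrm{out}}$ and $s$ be as in~\S\ref{ss:words}. For $V = I(V_0)$ and every binary word $w$, we have
\begin{equation}\label{eqn:realization}
L(n(w)\varpi_1)^H \cong \bk \otimes_{\F_p} \Hom_\Lambda\bigl(N_{\mathrm{out}},F_w(N_{\mathrm{in}})\bigr).
\end{equation}
\end{thm}

\begin{proof}
By~\eqref{eqn:steinberg} we have $L(n(w)\varpi_1) \cong \bigotimes_i V^{(t_i)}$. The first factor is induced. By the tensor identity and Frobenius reciprocity, the $H$-invariants are therefore obtained by extension of scalars from
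\[
\Bigl(V_0 \otimes \bigotimes_{i=1}^{r+1} \Bigl(\bigoplus_{\gamma \in \Gamma} {}^\gamma V_0\Bigr)^{(t_i)}\Bigr)^K.
\]
Now expand the tensor product and apply Lemma~\ref{lem:matching}.
\end{proof}

\section{Lifting to characteristic $0$}
\label{sec:lift}

The module $V_0$ is built from Frobenius twists, and there is no reason for it to lift. In this section we add a direct summand that makes it liftable and contributes nothing to~\eqref{eqn:realization}.

\subsection{Statement}

Let $\O = \Z_p[\pi]$, where $\pi^2 = p$. We say that a representation over $\F_p$ \emph{lifts} to $\O$ (or to $\Z_p$) if it is the reduction of a representation of the corresponding group scheme on a free module over that ring.

\begin{thm}\label{thm:lift}
Keep the setting of Theorem~\ref{thm:realization}. If $s$ is sufficiently large, there is an $H$-module $V$ that satisfies~\eqref{eqn:realization} for all $w$, and that comes from a representation of $K_\ad \rtimes \Gamma$ which lifts to $\O$.
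\end{thm}

Fix a norm on $\bX \otimes \mathbb{R}$. In this section, the symbol $O(\cdot)$ refers to constants that depend on the data fixed so far, but not on $s$, $w$ or $t$. For example, the weights of $V_0$ are $O(p^s)$.

\subsection{A lattice}

\begin{lem}\label{lem:split-lift}
Let $P$ be a $K$-module that lifts to $\Z_p$, and let $P' \subset P$ be a submodule. Then $P' \oplus P/P'$ lifts to $\O$.
\end{lem}

\begin{proof}
Let $P_\O$ be obtained from a lift of $P$ by extension of scalars, and let $J \subset P_\O$ be the preimage of $P'$. Since $\O/\pi^2 = \F_p[\pi]/(\pi^2)$, we have an isomorphism $P_\O/\pi^2P_\O \cong P \oplus \pi P$ of $K$-modules over $\F_p$. Both $J$ and $\pi J$ contain $\pi^2P_\O$, and their images are $P' \oplus \pi P$ and $\pi P'$. Hence $J/\pi J \cong P' \oplus P/P'$.
\end{proof}

Put $e = \lfloor 3s/2 \rfloor$, and let $\St_e = \nabla((p^e-1)\rho)$ be the $e$-th Steinberg module. As $\St_e$ is self-dual and $Q$ has a trivial quotient, there is an exact sequence
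\[
0 \to R \to D \to \F_p \to 0, \qquad \text{where } D = \St_e \otimes \St_e \otimes Q^{(e)}.
\]
The weights of $D$ lie in the root lattice, so $D$ is a $K_\ad$-module. Moreover ${}^\gamma D \cong D$ for all $\gamma \in \Gamma$. We set
\[
V_1 = V_0 \oplus (V_0 \otimes R).
\]

\begin{lem}\label{lem:V1-lifts}
If $s$ is large, then $V_1$ lifts to $\O$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:split-lift}, it is enough to lift
\[
V_0 \otimes D = (\St_e \otimes V_0) \otimes (\St_e \otimes Q^{(e)})
\]
to $\Z_p$. The second factor is $\nabla((p^e-1)\rho+2p^e(p-1)\rho)$ by the Andersen--Haboush theorem~\cite[II.3.19]{jantzen}, so it lifts.

If $s$ is large, then $(p^e-1)\rho \pm \eta$ is dominant for every weight $\eta$ of $V_0$. By the tensor identity and Kempf's vanishing theorem, $\St_e \otimes V_0$ and its dual then have good filtrations. So the first factor is tilting, and tilting modules lift to $\Z_p$~\cite[II.E]{jantzen}.

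The resulting lift of $V_1$ has weights in the root lattice, so it is a representation of $K_\ad$.
\end{proof}

\subsection{Vanishing of the additional terms}

\begin{lem}\label{lem:D-kills}
Let $\kappa > 0$. If $s$ is large enough in terms of $\kappa$, then for every $t \geq 0$ and every $K$-module $M$ whose weights have norm at most $\kappa p^{t+s}$, we have
\[
(M \otimes D^{(t)})^{K_{t+2s}} = 0.
\]
\end{lem}

\begin{proof}
We have $M^{K_t} \cong M'^{(t)}$, where the weights of $M'$ have norm at most $\kappa p^s$. So we may assume that $t = 0$. Put
\[
U = (M \otimes \St_e \otimes \St_e)^{K_e} = \Hom_{K_e}(\St_e, \St_e \otimes M).
\]
As a $K_eB$-module, $\St_e$ is induced from the character $(p^e-1)\rho$ of $B$, and over $B_e$ it is generated by a highest weight vector~\cite[II.3.18]{jantzen}. Frobenius reciprocity, followed by evaluation at that vector, therefore gives a $T$-equivariant injection $U \to M$.

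The weights of $U$ thus lie in $p^e\bX$ and have norm at most $\kappa p^s$. For large $s$ they are all zero. As $K$ is semisimple, it then acts trivially on $U$. Consequently
\[
(M \otimes D)^{K_{2s}} = U \otimes Q^{K_{2s-e}},
\]
which vanishes as soon as $2s-e \geq c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
We take $V = I(V_1)$. The assertion about lifting follows from Lemma~\ref{lem:V1-lifts} by induction of representations. Expand the invariants as in the proof of Theorem~\ref{thm:realization}. Besides the terms found there, we obtain terms that embed in spaces of the form
\begin{equation}\label{eqn:extra}
\Bigl(\bigotimes_{i=0}^{r+1} Y_i^{(t_i)} \otimes \bigotimes_{i \in S} D^{(t_i)}\Bigr)^K,
\end{equation}
with the $Y_i$ as in Lemma~\ref{lem:matching} and $S \subset \{0,\dots,r+1\}$ nonempty. We must show that these spaces vanish.

Let $j = \max S$ and $t = t_j$. We examine the restriction to $K_{t+2s}$ of each factor other than $D^{(t)}$.
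\begin{itemize}
\item For $i \geq j+2$, the factor $Y_i^{(t_i)}$ is trivial.
\item If $j \leq r$, the factor $Y_{j+1}^{(t_{j+1})}$ embeds in a sum of copies of a $K$-module whose weights are $O(p^{t+s})$. For $a_{j+1} \in \{0,1\}$ this follows from~\eqref{eqn:restriction}. For $a_{j+1} = \mathrm{out}$ it is clear, and for $a_{j+1} = \mathrm{in}$ the restriction is trivial.
\item For $i \leq j$, the weights of $Y_i^{(t_i)}$ are $O(p^{t_i+s})$.
\item For $i < j$, the weights of $D^{(t_i)}$ are $O(p^{t_i+2s})$, and $t_i \leq t-s$.
\end{itemize}
Summing geometric series, we see that the tensor product in~\eqref{eqn:extra} embeds over $K_{t+2s}$ in $M \otimes D^{(t)}$, for a $K$-module $M$ whose weights are $O(p^{t+s})$. The constant does not depend on $s$, $w$ or $S$, so Lemma~\ref{lem:D-kills} finishes the proof.
\end{proof}

\section{Undecidability}
\label{sec:undecidable}

It remains to choose the functors. We first express space-bounded computation in terms of representations of a quiver.

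\subsection{Machines and quivers}

A set $\cL$ of nonempty binary words is \emph{decidable in linear space} if it is decided by a deterministic Turing machine, with an arbitrary finite tape alphabet, whose head never leaves the cells occupied by the input. The two end cells are marked.

\begin{lem}\label{lem:machine}
If $\cL$ is decidable in linear space, there exist $\Lambda$, $F_0$, $F_1$, $N_{\mathrm{in}}$ and $N_{\mathrm{out}}$ such that for every nonempty word $w$,
\[
\dim \Hom_\Lambda\bigl(N_{\mathrm{out}},F_w(N_{\mathrm{in}})\bigr) =
\begin{cases} 1 & \text{if } w \in \cL,\\ 0 & \text{otherwise.}\end{cases}
\]
\end{lem}

\begin{proof}
Write a configuration of the machine on $r$ cells as a word of length $r$ in a finite alphabet $\Sigma_0$, by attaching the internal state to the scanned cell. Let $b = |\Sigma_0|$ and $\Sigma = \Sigma_0 \times \{0,\dots,b-1\}$. We view an element of $\Sigma^r$ as a pair $(x,h)$, where $x \in \Sigma_0^r$ and $0 \leq h < b^r$ is an integer written in base $b$.

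For $w$ of length $r$, define a directed graph on $\Sigma^r$ with two kinds of edges:
\begin{itemize}
\item $(x,h) \to (x',h+1)$, if $x$ is a nonhalting configuration with successor $x'$, and $h+1 < b^r$;
\item $(x,h) \to (x_w,0)$, if $x$ is an accepting configuration, where $x_w$ is the initial configuration for $w$.
\end{itemize}
Each vertex has at most one outgoing edge. Every cycle uses an edge of the second kind, and so passes through $(x_w,0)$. An accepting computation does not repeat a configuration, so it has fewer than $b^r$ steps. Hence the graph has exactly one cycle if $w \in \cL$, and none otherwise.

Let $A_w$ be the adjacency matrix. A function $\Sigma^r \to \F_p$ lies in $\ker(1-A_w)$ if and only if it is constant along edges and vanishes at each vertex with no outgoing edge. So $\dim\ker(1-A_w)$ is the number of cycles.

There is a deterministic finite automaton that reads the triples $(w_i,z_i,z_i')$ in order and decides whether $z \to z'$ is an edge. Indeed, it only has to check conditions on neighboring cells, count heads up to two, and store one carry. Let $\Theta$ be its set of states, $\theta_0$ its initial state, $\Theta^+$ its set of accepting states, and $\delta$ its transition function.

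Let $\Lambda$ be the path algebra whose modules are pairs of vector spaces $W_1$, $W_0$ with maps $\varphi_* : W_1 \to W_0$ and $\varphi_\theta : W_1 \to W_0$ for $\theta \in \Theta$. Define an exact functor $F_a$ by replacing $W_i$ with $W_i \otimes \F_p^\Sigma$, and the maps with
\[
\varphi'_* = \varphi_* \otimes \id, \qquad
\varphi'_{\theta'} = \sum_{\substack{\theta \in \Theta,\ y,y' \in \Sigma\\ \delta(\theta,(a,y,y')) = \theta'}} \varphi_\theta \otimes E_{y,y'},
\]
where $E_{y,y'}$ is the matrix unit. Let $N_{\mathrm{in}}$ be given by $W_1 = W_0 = \F_p$ and $\varphi_* = \varphi_{\theta_0} = 1$, with all other maps zero.

In $F_w(N_{\mathrm{in}})$, the map $\varphi_*$ is the identity. By induction on $r$, the $(z,z')$ entry of $\varphi_\theta$ is $1$ if the automaton ends in state $\theta$ on input $(w,z,z')$, and $0$ otherwise. Therefore
\[
\varphi_* - \sum_{\theta \in \Theta^+} \varphi_\theta = 1-A_w.
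\]
Taking the kernel of the left-hand side is a left exact functor on $\Lambda$-modules, and we let $N_{\mathrm{out}}$ be a module representing it.
\end{proof}

\subsection{An upper bound}

\begin{lem}\label{lem:pspace}
For any fixed $H$ and $V$, membership in $\cB(H,V)$ can be decided in space polynomial in the number of digits of $\lambda$.
\end{lem}

\begin{proof}
The group $H$ is generated by a maximal torus, finitely many root subgroups, and a finite subgroup. Choose bases of weight vectors in the finitely many modules $L(a)$, with $a$ a digit. In these bases, the root subgroups act by matrices of polynomials in one variable. These matrices, and those of the finite subgroup, have coefficients in a fixed finite field.

Suppose that $\lambda$ has $\ell$ digits, and use the tensor product basis in~\eqref{eqn:steinberg}. A vector is $H$-fixed if and only if it has weight zero, is fixed by the finite subgroup, and is killed by every nonconstant coefficient of the matrix of every root subgroup. This is a linear system of size $2^{O(\ell)}$. Each entry is determined by a sum of $\ell$ weights, or by a coefficient in a product of $\ell$ polynomials with boundedly many terms, so it can be computed in polynomial space.

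Over a fixed finite field, the rank of a matrix can be computed in uniform $\mathrm{NC}^2$~\cite{mulmuley}, and hence in space polylogarithmic in the size of the matrix. The lemma follows.
\end{proof}

\subsection{The dichotomy}

Recall that an integer sequence $f$ is \emph{$p$-regular} if its subsequences $n \mapsto f(p^jn+u)$, for $j \geq 0$ and $0 \leq u < p^j$, span a finitely generated abelian group~\cite{as}. Equivalently, $f$ is part of a finite system of linear recursions in the base-$p$ digits of $n$.

\begin{thm}\label{thm:undecidable}
Assume that $H^\circ$ is not a torus. For every $\cL$ decidable in linear space, there are an $H$-module $V$ and integers $c,s$ such that, with $n(w)$ as in~\eqref{eqn:positions} and $w$ nonempty,
\[
\dim L(n(w)\varpi_1)^H =
\begin{cases} 1 & \text{if } w \in \cL,\\ 0 & \text{otherwise.}\end{cases}
\]
The module $V$ comes from a representation of $K_\ad \rtimes \Gamma$ that lifts to characteristic~$0$. Moreover, $V$ can be chosen so that the following all hold, with $q = p^s$.
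\begin{enumerate}
\item\label{it:pspace} Deciding whether $L(n\varpi_1)^H \neq 0$, for $n$ written in base $p$, is PSPACE-complete.
\item\label{it:halting} No algorithm decides, given $a,b \in \mathbb{Q}$ such that $aq^m+b$ is a positive integer for all $m \geq 0$, whether $L((aq^m+b)\varpi_1)^H \neq 0$ for some $m \geq 0$.
\item\label{it:regular} The set $\cB(H,V)$ is not $p$-automatic, and the sequence $n \mapsto \dim L(n\varpi_1)^H$ is not $p$-regular.
\end{enumerate}
\end{thm}

\begin{proof}
The first two assertions follow from Theorem~\ref{thm:lift} and Lemma~\ref{lem:machine}.

For the rest, let $\cL'$ be the set of binary encodings of true quantified Boolean formulas, padded so that it is decidable in linear space. It is PSPACE-complete~\cite{sm}. Fix also a universal Turing machine, and put
\[
\cL = \{0u \mid u \in \cL'\} \cup \{1u10^m \mid \text{the machine halts on input $u$ within $m$ steps}\}.
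\]
This set is decidable in linear space.

The base-$p$ expansion of $n(0u)$ can be computed from $u$ in polynomial time. Together with Lemma~\ref{lem:pspace}, this proves~\eqref{it:pspace}.

If $p^t$ is the leading term of $n(1u1)$, then
\[
n(1u10^m) = n(1u1) + p^t(q+q^2+\cdots+q^m).
\]
This has the form $aq^m+b$, with $a$ and $b$ computable from $u$. An algorithm as in~\eqref{it:halting} would thus solve the halting problem.

Finally, increasing $m$ by one appends a fixed block of $s$ digits to $n(1u10^m)$. Suppose that $\cB(H,V)$ is $p$-automatic, or that the sequence in~\eqref{it:regular} is $p$-regular. In either case, there is a fixed rational square matrix $A$, say of size $g$, such that
\[
\dim L(n(1u10^m)\varpi_1)^H = \xi A^m v_u
\]
for a row vector $\xi$ and column vectors $v_u$. (In the first case we use that these dimensions are $0$ or $1$.) By the Cayley--Hamilton theorem, this sequence vanishes for all $m$ if it vanishes for $m < g$. So the universal machine would halt within $g$ steps whenever it halts, which is absurd. This proves~\eqref{it:regular}.
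\end{proof}

\begin{rmk}
Theorems~\ref{thm:torus} and~\ref{thm:undecidable} together say that $\cB(H,V)$ is $p$-automatic for all $V$ if and only if $H^\circ$ is a torus. For $H = \SL_2$, the latter theorem produces a homomorphism of $\O$-group schemes $\SL_2 \to \GL_N$. On the generic fiber, the integers $n$ for which the simple module of highest weight $n\varpi_1$ has a nonzero fixed vector form a submonoid of $\Z_{\geq 0}$. On the special fiber they form a PSPACE-complete set, although the decomposition maps of both groups are isomorphisms~\cite{serre,ahr}.
\end{rmk}

\end{document}
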